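\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Pure point spectrum in tight binding\\ and Kronig-Penney models\\
with substitution sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct primitive substitutions whose tight binding Hamiltonians have pure
point spectrum, for every sequence in the hull and every coupling
$\lambda\ge1$. This answers a question of Bovier and Ghez and disproves the
conjecture that substitution potentials always give singular continuous
spectrum. The eigenfunctions and the propagator decay uniformly like
$\exp(-c|n|^\beta)$, where $\beta<1$ can be prescribed, and the spectrum has
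dimension zero. The associated attractive Kronig-Penney models have pure point
spectrum at negative energies.
\end{abstract}

\section{Introduction}

Schr\"odinger operators with substitution potentials are the standard one
dimensional models for electrons in a quasicrystal. Since the work of Kohmoto
et al.\ \cite{KKT} and Ostlund et al.\ \cite{OPRSS}, their states have been
thought of as critical, that is, neither extended nor localized. In their
account of the rigorous theory, Bovier and Ghez \cite{BG} argued that
self-similarity makes singular continuous spectrum the natural conjecture for
this class. They singled out two problems: to exclude absolutely continuous
spectrum for all aperiodic substitution sequences, and to decide whether any
such sequence produces point spectrum. The first has long been solved. In this
article we solve the second.

We begin with the models. A {\it substitution} $\xi$ assigns a finite word to
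each letter of a finite alphabet $\mathcal A$, and acts on words and sequences
letter by letter. It is {\it primitive} if, for some $k$, each word $\xi^k(a)$
contains all letters. A {\it substitution sequence} is a one-sided sequence $u$
with $\xi(u)=u$. Its {\it hull} $\Omega$ consists of the two-sided sequences all
of whose finite words occur in $u$. (In \cite{BG}, $u$ is continued to the left
by reflection, which may create a defect at the origin. We use the hull, as is
now customary.) Given $\omega\in\Omega$ and $v:\mathcal A\to\R$, the tight
binding Hamiltonian on $\ell^2(\Z)$ is
\begin{equation}\label{H}
H\psi(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n),
\end{equation}
with $V(n)=v(\omega_n)$. Our letters will be the integers $1,\dots,d$, and we
shall also consider the Kronig-Penney operator on $L^2(\R)$
\begin{equation}\label{KP}
H_{KP}=-\frac{d^2}{dx^2}-g\sum_{n\in\Z}\omega_n\,\delta(x-n).
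\end{equation}

Singular continuous spectrum was established for the Fibonacci sequence by
S\"ut\H o \cite{Su} and Bellissard et al.\ \cite{BIST}, and for the period
doubling and Thue-Morse sequences in \cite{BBG}. The spectrum was shown to have
zero measure for a large class of substitutions in \cite{BG93}, and then for
all aperiodic primitive substitution potentials by Lenz \cite{Le} and Liu et
al.\ \cite{LTWW}. Eigenvalues have been excluded in many cases with the help of
palindromes \cite{HKS} or of repeated words \cite{Da,DKL}. For codings of
rotations by two intervals, the second method goes back to Delyon and Petritis
\cite{DP}, and its scope has recently been determined by Hetzel and Pavlov
\cite{HP}. We refer to \cite{Dsur,DEG} for surveys. In the other direction,
there is numerical evidence of localization for the Rudin-Shapiro sequence
\cite{DJR}, and eigenvalues can occur for some non-primitive substitutions with
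non-minimal hull \cite{EG}. To our knowledge, no primitive substitution was
known for which even one of the operators (\ref{H}) has an eigenvalue. We prove
the following.

\begin{theorem}\label{main}
For every $\beta\in(0,1)$ there are a primitive substitution on an alphabet
$\{1,\dots,d\}$, with an aperiodic fixed point, and constants $C,c>0$ such that
the following holds for $v(a)=\lambda a$, every $\lambda\ge1$ and every
$\omega\in\Omega$.
\begin{enumerate}
\item $H$ has an orthonormal basis of eigenfunctions $\psi_j$, and there are
sites $n_j$ such that $|\psi_j(n)|\le Ce^{-c|n-n_j|^\beta}$ for all $n$.
\item For all $x,y\in\Z$,
$\ \sup_{t\in\R}|\langle\delta_x,e^{-itH}\delta_y\rangle|\le
Ce^{-c|x-y|^\beta}$.
\item The spectrum of $H$ has box counting dimension zero, and hence Hausdorff
dimension zero.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For the same substitution, every $g\ge1$ and every $\omega\in\Omega$, the
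operator $H_{KP}$ has only point spectrum in the set
$\{E:\ g\,|\sin\sqrt E/\sqrt E|\ge1\}$. This set contains the negative
spectrum, which is not empty.
\end{corollary}

The range of $\beta$ is optimal. For every primitive substitution and every
energy in the spectrum, the transfer matrices grow subexponentially, uniformly
on the hull \cite{Le}. Hence no eigenfunction can decay exponentially.

Our sequences are obtained by sampling a monotone step function along the
golden rotation. The closest earlier work is that of Jitomirskaya and
Kachkovskiy \cite{JK1,JK2} on monotone quasiperiodic potentials. We take from
them the bound on the fluctuations of the eigenvalue count (Lemma \ref{count}),
and the covering of the resonant phases by few short arcs followed by a
pigeonhole argument (Section 4), which adapts the scheme of \cite{Ji}.
Jitomirskaya, Levi and Stoiber \cite{JLS} allow flat pieces in the sampling
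function, by showing that an eigenfunction has some weight on the sites where
the potential moves with the phase. Lemma \ref{lift} is a scale dependent form
of that idea.

These papers need a positive slope on some interval, and they prove
localization where the Lyapunov exponent is positive. Here the slope is zero,
and so is the Lyapunov exponent on the whole spectrum. The new ingredient is
Proposition \ref{slow}, a differential inequality with delay for the Lyapunov
exponent at complex energies. It shows that this exponent decreases so slowly
near the real axis that, at each finite scale, it is as useful as a positive
one.

\section{Sequences and staircases}

We first isolate the property of the potential that produces localization, and
then show that a substitution can have it.

Let $\|x\|$ be the distance from $x$ to $\Z$. We say that $\alpha$ is {\it of
type $A$}, where $A\ge2$ is an integer, if $\|n\alpha\|\ge1/(An)$ for all
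$n\ge1$. Every irrational with bounded partial quotients is of some type. A
{\it denominator} will mean the denominator of a continued fraction convergent
of $\alpha$, including $1$. The definition and the inequality
$|q_k\alpha-p_k|<1/q_{k+1}$ give three familiar facts.
\begin{enumerate}
\item[(D1)] For each $x\ge1$ there is a denominator in $(x/A,x]$.
\item[(D2)] If $q$ is a denominator, then $\|q\alpha\|<1/q$, and $q$
consecutive points $\theta+j\alpha$ cut the circle $\R/\Z$ into arcs shorter
than $2/q$.
\item[(D3)] If $0<|i-j|\le n$, then $\|i\alpha-j\alpha\|\ge1/(An)$.
\end{enumerate}

Let $f:\R\to\R$ be $1$-periodic, right continuous and nondecreasing on $[0,1)$,
with finitely many values. Let $\lambda\ge1$ and $0<\eps<1$, and put
$D=\{x\in\R: f(x)-f(x-0)\ge\lambda\}$. We call $f$ an {\it
$(\eps,\lambda)$-staircase} for $\alpha$ if the following conditions hold.
\begin{enumerate}
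\item[(S1)] For every integer $m\ge1$ and every interval
$I=(\theta,\theta+\eps/m]$ there is an integer $j$, $0\le j<m$, such that both
$I+j\alpha$ and $I+(j+1)\alpha$ meet $D$.
\item[(S2)] $\max f-\min f\le(\lambda/\eps)^2$.
\end{enumerate}
The essential condition is (S1). It says that $m$ sites suffice to detect a
change of the phase by $\eps/m$, whereas the rotation needs a time of order
$m/\eps$ to return that close to its starting point.

Put $V_\theta(n)=f(\theta+n\alpha)$. Let $\Omega_f$ be the set of potentials
that agree, on each finite set of sites, with some $V_\theta$.

\begin{theorem}\label{stair}
For each $A$ and $\beta\in(0,1)$ there are $\eps_0,C,c>0$ with the following
property. Let $\alpha$ be of type $A$, let $f$ be an $(\eps,\lambda)$-staircase
with $\eps\le\eps_0$, and let $V\in\Omega_f$. Then every polynomially bounded
solution of $H\psi=E\psi$ is square summable, and $H$ satisfies assertions 1--3
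of Theorem \ref{main}.
\end{theorem}

Staircases with small $\eps$ exist for every such $\alpha$.

\begin{lemma}\label{dense}
If $\alpha$ is of type $A$ and $D$ contains
$$D_N=\{(i-l\alpha)/N:\ i,l\in\Z,\ 1\le l\le2N\},$$
then {\rm(S1)} holds with $\eps=2A/N^2$.
\end{lemma}

\begin{proof}
By (D1) and (D2), the numbers $i-l\alpha$ with $i\in\Z$ and $N<l\le(m+1)N$ leave
gaps shorter than $2A/(mN)$ in $\R$. So $I$ contains a point $x=(i-l\alpha)/N$
with $l$ in this range. Choose $j$, $0\le j<m$, with $N<l-jN\le2N$. Then
$x+j\alpha$ and $x+(j+1)\alpha$ lie in $D_N$.
\end{proof}

For the rest of this section let $\alpha=(\sqrt5-1)/2$, so that
$\alpha^2=1-\alpha$. This number is of type $3$: if $p$ is the integer closest
to $n\alpha$, then $|n\alpha-p|\,(n/\alpha+p)=|n^2-np-p^2|\ge1$ and
$n/\alpha+p\le3n$.

The link between codings of quadratic rotations and substitutions is well known
(see e.g.\ \cite{Ad}). We need a version with prescribed break points, and give
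it explicitly. For $x=(i-l\alpha)/N$ let $x^*=x+l\sqrt5/N$ be its algebraic
conjugate, obtained by replacing $\alpha$ with $-1/\alpha$. Define
$$X_N=\{x\in[0,1):\ Nx\in\Z+\alpha\Z,\ 0\le x^*\le6\}.$$
At most $5N$ values of $l$ occur here, each with at most $N$ values of $i$. Thus
$X_N$ has $d\le5N^2$ elements. It contains $0$ and $\alpha^2$, and it contains
$D_N\cap[0,1)$ because $1+2\sqrt5<6$. List its elements as
$0=x_1<\dots<x_d$, put $x_{d+1}=1$, and let $\iota(x)=a$ for
$x\in[x_a,x_{a+1})$. With
$$g_0(y)=\alpha^2y,\qquad g_1(y)=\alpha^2y+\alpha,\qquad
g_2(y)=\alpha^2y+\alpha^3,$$
which all map $[0,1)$ into itself, our substitution is
\begin{equation}\label{xi}
\xi_N(a)=\begin{cases}
\iota(g_0x_a)\ \iota(g_1x_a)&\text{if }x_a<\alpha^2,\\
\iota(g_0x_a)\ \iota(g_1x_a)\ \iota(g_2x_a)&\text{if }x_a\ge\alpha^2.
\end{cases}
\end{equation}
Let $Ry=y+\alpha \bmod 1$, and let $u(y)=(\iota(R^ny))_{n\ge0}$.

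\begin{lemma}\label{subst}
The substitution $\xi_N$ is primitive, and $u(0)$ is an aperiodic fixed point.
\end{lemma}

\begin{proof}
Suppose that $y\in[0,1)$ and $x=g_t(y)\in X_N$. Since $\alpha^{-2}=2+\alpha$, we
have $Ny\in\Z+\alpha\Z$. Moreover $y^*-\alpha^2x^*$ equals $0$, $\alpha$ or
$1/\alpha$ for $t=0,1,2$. Hence $0\le y^*\le6\alpha^2+1/\alpha<6$, and
$y\in X_N$. It follows that $g_t([x_a,x_{a+1}))$ has no point of $X_N$ in its
interior, so $\iota\circ g_t$ is constant on $[x_a,x_{a+1})$. As
$\alpha^2\in X_N$, we may therefore replace $x_a$ in (\ref{xi}) by any $y$ with
$\iota(y)=a$.

Using $2\alpha-1=\alpha^3$, one checks that $R$ acts by
\begin{align*}
&g_0y\mapsto g_1y\mapsto g_0Ry&&\text{if }y<\alpha^2,\\
&g_0y\mapsto g_1y\mapsto g_2y\mapsto g_0Ry&&\text{if }y\ge\alpha^2.
\end{align*}
Thus $\xi_N(u(y))=u(\alpha^2y)$, and $u(0)$ is fixed. The word $\xi_N^k(a)$ codes
a piece of orbit of length at least $2^k$. For large $k$ it therefore contains
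every letter. Finally, all powers of $R$ have dense orbits and $\iota$ takes
different values on different intervals, so $u(0)$ is not eventually periodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{stair}]
Let $f=v\circ\iota$ on $[0,1)$, extended periodically. By Lemma \ref{subst},
the potentials coming from the hull of $u(0)$ lie in $\Omega_f$. By Lemma
\ref{dense}, $f$ is a $(6/N^2,\lambda)$-staircase provided that $N\ge3$ and
\begin{equation}\label{v}
v(a+1)-v(a)\ge\lambda\ge1\quad(1\le a<d),\qquad v(d)-v(1)\le(\lambda N^2/6)^2.
\end{equation}
For $v(a)=\lambda a$ this holds once $N\ge14$. It remains to choose $N$ so that
also $6/N^2\le\eps_0$.
\end{proof}

No tuning of the potential is involved. The conclusions hold under (\ref{v}),
and so for any strictly increasing $v$ multiplied by a sufficiently large
coupling constant.

\section{Eigenvalue counts and Lyapunov exponents}

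We now fix $\alpha$, $\beta$ and $f$ as in Theorem \ref{stair}. The following
constants depend only on $A$:
\begin{gather*}
C_1=8A+5,\qquad C_2=10C_1,\qquad K=2C_2+10,\\
C_3=6KA^2C_1,\qquad B=200AC_2+40.
\end{gather*}
We put $\tau=2C_3\eps$ and take $\eps$ so small that
\begin{equation}\label{small}
3A^2(A+1)KB\,\eps<1,\qquad(2K)^\tau<2,\qquad
\tau\le\min\{1/20,\ 1/\beta-1\}.
\end{equation}
This defines $\eps_0$. Put $L=\ln(\lambda/\eps)$. Then $L\ge5$,
$\eps\ge e^{-L}$, $2A\eps\le1$ and $480K\eps\le1$.

Let $H_n(\theta)$ be the restriction of (\ref{H}), with $V=V_\theta$, to the
sites $0,\dots,n-1$. Let $\nu_n(\theta,E)$ be the number of its eigenvalues
that are at most $E$, and let $\Delta_n(\theta,z)=\det(H_n(\theta)-z)$, with
$\Delta_0=1$ and $\Delta_{-1}=0$. All spectra lie in
$J=[\min f-2,\max f+2]$. We use two standard facts (see \cite{CL}). The
integrated density of states
$k(E)=\lim_n n^{-1}\int_0^1\nu_n(\theta,E)\,d\theta$ exists and is continuous.
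The Lyapunov exponent is nonnegative and is given, for all complex $z$, by the
Thouless formula $\gamma(z)=\int\ln|x-z|\,dk(x)$.

Monotonicity enters as follows. If $\theta<\theta'$, the $j$-th entry of the
diagonal matrix $H_n(\theta')-H_n(\theta)$ can be negative only if
$(\theta+j\alpha,\theta'+j\alpha]$ contains an integer. By the min-max
principle,
\begin{equation}\label{mono}
\nu_n(\theta',E)\le\nu_n(\theta,E)+
\#\{0\le j<n:\ \lfloor\theta'+j\alpha\rfloor>\lfloor\theta+j\alpha\rfloor\}.
\end{equation}
The next lemma is essentially contained in \cite{JK1,JK2}. We include a proof,
because it is crucial that the constant does not depend on $f$.

\begin{lemma}\label{count}
For every denominator $q$ and all real $\theta$ and $E$,
$$|\nu_q(\theta,E)-qk(E)|\le C_1.$$
\end{lemma}

\begin{proof}
Removing one bond changes an eigenvalue count by at most one. Take any
$\theta,\theta'$, and write $q\alpha\equiv\eta \pmod 1$ with $|\eta|<1/q$. By
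(D2) there is $j$, $0\le j<q$, such that $\theta'+j\alpha\equiv\theta+t$ with
$t\in[1/q,3/q]$. Removing at most one bond from each of $H_q(\theta')$ and
$H_q(\theta)$ gives
$$H_j(\theta')\oplus H_{q-j}(\theta'+j\alpha)\qquad\text{and}\qquad
H_{q-j}(\theta)\oplus H_j(\theta+(q-j)\alpha).$$
Modulo one, the phases of the blocks $H_{q-j}$ and $H_j$ on the left exceed
those on the right by $t$ and $t-\eta$, respectively. Both numbers lie in
$[0,4/q]$. By (D3), the last term in (\ref{mono}) is at most $4A+1$ for each
pair of blocks. Hence $\nu_q(\theta',E)\le\nu_q(\theta,E)+8A+4$, and the same
holds with $\theta$ and $\theta'$ exchanged. Cutting a long box into boxes of
length $q$ shows that $|qk(E)-\int_0^1\nu_q(\theta,E)\,d\theta|\le1$, which
completes the proof.
\end{proof}

If $\mu_1,\dots,\mu_q$ are the eigenvalues of $H_q(\theta)$ and $h\in C^1(J)$,
integration by parts now gives
\begin{equation}\label{koksma}
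\Big|\sum_jh(\mu_j)-q\int h\,dk\Big|\le C_1\int_J|h'(x)|\,dx.
\end{equation}

From here on we fix $E\in J$; all estimates will be uniform in $E$. Our main
objects are the functions
$$\Gamma(s)=\gamma(E+ie^{-s}),\qquad
\rho(s)=-\Gamma'(s)=\int\frac{e^{-2s}}{(x-E)^2+e^{-2s}}\,dk(x),\qquad s\ge0.$$
Both are decreasing. We first collect some crude bounds.

\begin{lemma}\label{start}
For all $s\ge0$ we have $e^{-s}\le\Gamma(s)\le3L$ and $\rho(s)\le30\eps$. For
$0\le s\le2KL$ we have $\Gamma(s)\ge L/8$.
\end{lemma}

\begin{proof}
By (S2), $|x-E-ie^{-s}|\le e^{2L}+5\le e^{3L}$ for $x\in J$. So $\Gamma\le3L$.

The hopping term has norm at most $2$. Hence, for $a<b$, the increment
$k(b)-k(a)$ is at most the length $\ell$ of the interval
$\{\theta\in[0,1): a-2\le f(\theta)\le b+2\}$. By (S1) with $m=1$, the interior
of this interval contains at least $\ell/\eps-1$ points of $D$. Therefore
$\lambda(\ell/\eps-1)\le b-a+4$, and
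$$k(b)-k(a)\le\eps\,\big(5+(b-a)/\lambda\big).$$
Summing over unit intervals gives
$\rho(s)\le\rho(0)\le12\eps\sum_{j\ge0}(1+j^2)^{-1}\le30\eps$. Also, the set
$|x-E|\le e^L/8$ has $dk$-measure at most $5\eps+1/4\le1/2$. Since
$\ln|x-E-i|\ge0$, we get $\Gamma(0)\ge\frac12(L-\ln8)\ge L/4$. For $s\le2KL$ it
follows that $\Gamma(s)\ge L/4-60KL\eps\ge L/8$.

Finally, $\gamma$ is nonnegative and harmonic in the upper half plane. Harnack's
inequality gives $\Gamma(s)\ge e^{-s}\Gamma(0)\ge e^{-s}$.
\end{proof}

Let $P_n(\theta)$ be the product of the transfer matrices at energy $E$ over the
sites $0,\dots,n-1$. It has determinant one. Up to signs, its entries are
$\Delta_n(\theta,E)$, $\Delta_{n-1}(\theta,E)$, $\Delta_{n-1}(\theta+\alpha,E)$
and $\Delta_{n-2}(\theta+\alpha,E)$.

\begin{lemma}\label{det}
Let $q$ be a denominator, $s\ge L$ and $\delta=e^{-s}$.
\begin{enumerate}
\item[(a)] For all $\theta$ and $0\le n\le q$,
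$\ \ln\|P_n(\theta)\|\le q\Gamma(s)+C_2s$.
\item[(b)] If $H_q(\theta)$ has no eigenvalue in $(E-\delta,E+\delta]$, then
$$\ln|\Delta_q(\theta,E)|\ge q\Gamma(s)-q\rho(s)-C_2s.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=E+i\delta$. The variation of $\ln|x-z|$ on $J$ is at most
$2(3L+s)\le8s$. By (\ref{koksma}),
\begin{equation}\label{complex}
\big|\ln|\Delta_q(\theta,z)|-q\Gamma(s)\big|\le8C_1s.
\end{equation}
For $0\le n<q$, Cramer's rule identifies
$\Delta_n(\theta,z)/\Delta_q(\theta,z)$, up to sign, with the entry $(n,q-1)$
of $(H_q(\theta)-z)^{-1}$. Its modulus is thus at most $e^s$. The zeros of
$\Delta_n(\theta,\cdot)$ are real, so for all $n\le q$
$$|\Delta_n(\theta,E)|\le|\Delta_n(\theta,z)|\le e^{q\Gamma(s)+(8C_1+1)s}.$$
The norm of a two-by-two matrix is at most twice the largest modulus of an
entry, and (a) follows.

In (b), the numbers $w_j=\delta^2/(\mu_j-E)^2$ are at most one. Hence
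$$\ln\frac{|\Delta_q(\theta,z)|}{|\Delta_q(\theta,E)|}
=\frac12\sum_j\ln(1+w_j)\le\sum_j\frac{w_j}{1+w_j}\le q\rho(s)+2C_1.$$
The last step is (\ref{koksma}) for $h(x)=\delta^2/((x-E)^2+\delta^2)$. Together
with (\ref{complex}) this proves (b).
\end{proof}

We next show that a small increase of the phase carries eigenvalues across a
whole window around $E$. Call an interval of phases {\it $n$-free} if it
contains no point of $\Z-j\alpha$, $0\le j<n$. For $t\ge L$, let $m(t)$ be the
largest denominator not exceeding $3t/\Gamma(t)$. It exists because
$\Gamma\le3L$, and by (D1)
\begin{equation}\label{m}
\frac{3t}{A\Gamma(t)}<m(t)\le\frac{3t}{\Gamma(t)}.
\end{equation}

\begin{lemma}\label{lift}
Let $t\ge L$, $m=m(t)$, $\delta=e^{-Kt}$ and $m<n\le m/\eps$. If
$\theta'=\theta+\eps/m$ and $[\theta,\theta']$ is $n$-free, then
$$\nu_n(\theta',E+\delta)\le\nu_n(\theta,E-\delta).$$
\end{lemma}

\begin{proof}
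By Lemma \ref{det}(a), transfer matrices over at most $m$ sites, and their
inverses, have norm at most $\Lambda=e^{(C_2+3)t}$. By Lemma \ref{start},
$n\le3te^t/\eps\le e^{3t}$. The choice of $K$ then gives
\begin{equation}\label{delta}
\delta\le\frac1{25\,n\Lambda^2}.
\end{equation}

The diagonal matrix $H_n(\theta')-H_n(\theta)$ is nonnegative. Let $S$ be the
union of all pairs $\{j,j+1\}\subset[0,n-1]$ on which both of its entries are at
least one. By (S1), any $m+1$ consecutive sites of the box contain such a pair.
If $W$ is multiplication by the indicator function of $S$, then
$H_n(\theta')\ge H_n(\theta)+W$.

Suppose that the assertion fails. Let $r=\nu_n(\theta,E-\delta)+1$, and let
$\mu(b)$ be the $r$-th eigenvalue of $H_n(\theta)+bW$, $0\le b\le1$. It is
simple, and hence smooth in $b$. It is also nondecreasing, and
$E-\delta<\mu(0)\le\mu(1)\le E+\delta$. So $\mu'(b)\le2\delta$ for some $b$. By
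first order perturbation theory, the corresponding normalized eigenvector
satisfies
$$\sum_{j\in S}|\psi(j)|^2\le2\delta.$$
Choose $x$ with $|\psi(x)|\ge n^{-1/2}$. By (\ref{delta}), $x\notin S$. Let $y$
be a point of $S$ closest to $x$, so that $|x-y|\le m$. We assume $y<x$; the
other case is symmetric. Then $y+1\notin S$, so $y-1\in S$, and the vector
$(\psi(y),\psi(y-1))$ has norm at most $\sqrt{2\delta}$. For $y\le j<x$,
$$\psi(j+1)=(E-V_\theta(j))\psi(j)-\psi(j-1)+e_j,\qquad
e_j=(\mu(b)-E-bW(j))\psi(j).$$
In this range $W(j)$ vanishes except at $j=y$. Hence
$\sum|e_j|\le\delta\sqrt n+\sqrt{2\delta}$. Variation of constants and
(\ref{delta}) give
$$n^{-1/2}\le|\psi(x)|\le\Lambda\big(2\sqrt{2\delta}+\delta\sqrt n\big)
\le\Big(\frac{2\sqrt2}5+\frac1{25}\Big)n^{-1/2},$$
a contradiction.
\end{proof}

These estimates form a loop. The value of $\Gamma$ at one scale bounds the
transfer matrices. By Lemma \ref{lift}, this limits the number of states in a
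much smaller energy window. That number in turn controls how much $\Gamma$ can
decrease at the next scale. Each turn of the loop comes with the small factor
$\eps$.

\begin{proposition}\label{slow}
For all $s>0$,
\begin{equation}\label{doubling}
\Gamma(s/2K)\le2\Gamma(s)\qquad\text{and}\qquad s\rho(s)\le\tau\Gamma(s).
\end{equation}
In particular, $\Gamma(s)\ge\frac L8(L/s)^\tau$ for $s\ge L$.
\end{proposition}

\begin{proof}
We first show that, for all $s>0$,
\begin{equation}\label{delay}
-s\Gamma'(s)=s\rho(s)\le C_3\,\eps\,\Gamma(s/2K).
\end{equation}
For $s\le2KL$, Lemma \ref{start} gives
$s\rho(s)\le60KL\eps\le480K\eps\,\Gamma(s/2K)$, and $480K\le C_3$.

Now let $s=2Kt$ with $t\ge L$. Put $m=m(t)$ and $\delta=e^{-Kt}$. Choose a
denominator $q$ with $m/(2A\eps)<q\le m/(2\eps)$; then $q>m$. The $q$ points
$-j\alpha$, $0\le j<q$, leave a gap of length at least $1/q\ge2\eps/m$ in the
circle. So there is a closed $q$-free interval of length $\eps/m$. Lemmas
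\ref{count} and \ref{lift}, together with (\ref{m}), yield
$$k(E+\delta)-k(E-\delta)\le\frac{2C_1}q\le\frac{4AC_1\eps}m
\le2A^2C_1\eps\,\frac{\Gamma(t)}t.$$
The integrand defining $\rho(s)$ is at most one. For $|x-E|\ge\delta$ it is at
most
$$e^{-2s}/\delta^2=e^{-2Kt}\le e^{-3t}\le\eps\,\Gamma(t)/t,$$
since each of $\eps$, $\Gamma(t)$ and $1/t$ is at least $e^{-t}$. Thus
$\rho(s)\le3A^2C_1\eps\,\Gamma(t)/t$, which is (\ref{delay}).

The ratio $\Gamma(s/2K)/\Gamma(s)$ is continuous and equals one at $s=0$.
Suppose that it reaches the value $2$, for the first time at $s_1$. By
(\ref{delay}), $-\Gamma'(s)/\Gamma(s)\le\tau/s$ on $(0,s_1]$. Integrating from
$s_1/2K$ to $s_1$ gives $2\le(2K)^\tau$, contrary to (\ref{small}). This proves
the first inequality in (\ref{doubling}), and the second follows from
(\ref{delay}). Integrating the second from $L$ to $s$, and using
$\Gamma(L)\ge L/8$, gives the last assertion.
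\end{proof}

\section{Localized states and spectra}

We can now show that a solution cannot be large at two sites whose distance is
comparable to the scale on which it is observed.

\begin{proposition}\label{two}
Let $V\in\Omega_f$, $E\in J$, and let $\psi$ be any solution of $H\psi=E\psi$.
Let $q\ge8KB$ be a denominator, and let $q\le|x-y|\le Aq$. Then at least one of
the sites $w\in\{x,y\}$ satisfies
\begin{equation}\label{regular}
|\psi(w)|\le\exp\Big(-\frac{q^\beta}{8B}\Big)\max_{|j-w|\le q}|\psi(j)|.
\end{equation}
\end{proposition}

\begin{proof}
Only finitely many sites are involved, so we may assume that
$V=V_{\theta_0}$ for some $\theta_0$.

{\it The scale.} The function $s/\Gamma(s)$ increases continuously to infinity,
and by Lemma \ref{start} it is at most $8K$ at $s=KL$. So there is $s\ge KL$
with
$$q\Gamma(s)=Bs.$$
Proposition \ref{slow} gives $(s/L)^{1+\tau}\ge q/(8B)$. Since
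$1/(1+\tau)\ge\beta$, we obtain
\begin{equation}\label{s}
s\ge q^\beta/(8B).
\end{equation}
Put $t=s/K$, $m=m(t)$ and $\delta=e^{-s}=e^{-Kt}$. By (\ref{doubling}),
$\Gamma(s)\le\Gamma(t)\le2\Gamma(s)$. Hence (\ref{m}) gives $q/(AKB)<m<q$. By
(\ref{small}),
\begin{equation}\label{ell}
\ell:=\frac{3\eps}m<\frac1{A(A+1)q}.
\end{equation}
In particular $q\le m/\eps$, so Lemma \ref{lift} applies with $n=q$.

{\it The resonant phases.} Call $\theta$ {\it resonant} if $H_q(\theta)$ has an
eigenvalue in $(E-\delta,E+\delta]$. We claim that the resonant phases are
covered, modulo one, by $q$ arcs of length at most $\ell$. Consider the integer
valued functions
$$F_\pm(\theta)=\sum_{j=0}^{q-1}\lfloor\theta+j\alpha\rfloor
-\nu_q(\theta,E\pm\delta).$$
They are nondecreasing by (\ref{mono}), and $F_\pm(\theta+1)=F_\pm(\theta)+q$.
A phase is resonant exactly when $F_+(\theta)<F_-(\theta)$, that is, when it
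belongs to one of the sets
$$I_r=\{\theta\in\R:\ F_+(\theta)<r\le F_-(\theta)\},\qquad r\in\Z.$$
Each $I_r$ is an interval, possibly empty, and $I_{r+q}=I_r+1$.

Suppose that $I_r$ contains a closed interval of length $\ell$. By (D3) and
(\ref{ell}), this interval contains at most one of the points of
$\Z-j\alpha$, $0\le j<q$. So its first or its last third is $q$-free. Call this
third $[\theta,\theta']$. Lemma \ref{lift} gives
$F_+(\theta')\ge F_-(\theta)\ge r$, which contradicts $\theta'\in I_r$. The
claim follows.

{\it The other phases.} Choose a denominator $q'$ in $(q/(10A),q/10]$. An
interval of $n\le4q/5$ sites splits into $p=\lceil n/q'\rceil$ intervals of at
most $q'$ sites, where $p\le8A$ and $pq'\le9q/10$. Lemma \ref{det}(a) gives, for
every phase $\theta''$,
$$\ln|\Delta_n(\theta'',E)|\le\ln\|P_n(\theta'')\|
\le\tfrac9{10}q\Gamma(s)+8AC_2s.$$
By (\ref{doubling}), $\rho(s)\le\Gamma(s)/20$. If $\theta$ is not resonant,
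Lemma \ref{det}(b) therefore shows that
\begin{equation}\label{green}
\frac{|\Delta_n(\theta'',E)|}{|\Delta_q(\theta,E)|}
\le\exp\Big(-\frac{q\Gamma(s)}{20}+10AC_2s\Big)=e^{-2s},
\qquad 0\le n\le\frac{4q}5.
\end{equation}

{\it A good box.} Consider the integers $a$ such that $q/5\le w-a\le4q/5$ for
$w=x$ or for $w=y$. The two ranges are disjoint, and each contains at least
$3q/5-1>q/2$ integers. Any two of these integers differ by at most $(A+1)q$. By
(D3) and (\ref{ell}), no two of the phases $\theta_0+a\alpha$ lie in the same
arc of length $\ell$. There are more than $q$ of them, so one is not resonant.

Take this $a$ and the corresponding $w$. Put $b=a+q-1$, and let $G$ be the
resolvent at $E$ of the restriction of $H$ to $[a,b]$. Then
$$\psi(w)=-G(w,a)\psi(a-1)-G(w,b)\psi(b+1).$$
By Cramer's rule, $|G(w,a)|$ and $|G(w,b)|$ are ratios of the form
(\ref{green}), with $n=b-w$ and $n=w-a$. Since $2e^{-2s}\le e^{-s}$, inequality
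(\ref{regular}) follows from (\ref{s}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{stair}]
We use Schnol's theorem \cite{CL}: the energies with a nonzero polynomially
bounded solution lie in the spectrum, and they carry every spectral measure.

Let $\psi$ be such a solution, and let $\psi(x)\ne0$. For large $q$,
(\ref{regular}) fails at $w=x$. It therefore holds at every $y$ with
$q\le|y-x|\le Aq$. By (D1) these ranges cover all sufficiently distant sites,
so $\psi$ decays faster than any power and is square summable. The spectral
measures are thus carried by the countable set of eigenvalues, and $H$ has an
orthonormal basis of eigenfunctions $\psi_j$.

Let $n_j$ be a site where $|\psi_j|$ is maximal. At this site (\ref{regular})
fails for every $q$. Hence it holds at $n$, with some $q>|n-n_j|/A$, as soon as
$|n-n_j|\ge8AKB$. For constants depending only on $A$ we obtain
\begin{equation}\label{ule}
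|\psi_j(n)|\le C\,|\psi_j(n_j)|\,e^{-c|n-n_j|^\beta},\qquad n\in\Z.
\end{equation}
This proves assertion 1.

For each site $n$ we have $\sum_{j:\,n_j=n}|\psi_j(n)|^2\le1$. So (\ref{ule})
gives
$$|\langle\delta_x,e^{-itH}\delta_y\rangle|\le\sum_j|\psi_j(x)\psi_j(y)|
\le C^2\sum_ne^{-c|x-n|^\beta-c|y-n|^\beta}
\le C'e^{-\frac c2|x-y|^\beta}.$$
After renaming the constants, this is assertion 2.

Finally, restrict $\psi_j$ to $[n_j-n,n_j+n]$. By (\ref{ule}), the result is an
approximate eigenvector of the restriction of $H$ to this box. The eigenvalue
of $\psi_j$ therefore lies within $2Ce^{-cn^\beta}$ of an eigenvalue of some
$H_{2n+1}(\theta)$. If $f$ has $d$ jumps per period, there are at most
$d(2n+1)$ different matrices $H_{2n+1}(\theta)$. The spectrum is the closure of
the set of eigenvalues, so for every $n$ it is covered by $d(2n+1)^2$ closed
intervals of length $4Ce^{-cn^\beta}$. This proves assertion 3.
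\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the classical reduction to a difference equation (see \cite{BFLT}). Put
$\sigma(E)=\sin\sqrt E/\sqrt E$, with $\sigma(0)=1$. A solution of
$H_{KP}\psi=E\psi$ is free between the integers and satisfies
$\psi'(n+0)-\psi'(n-0)=-g\omega_n\psi(n)$. Hence
$$\psi(n+1)+\psi(n-1)+g\sigma(E)\,\omega_n\psi(n)=2\cos(\sqrt E)\,\psi(n).$$
If $g\sigma(E)\ge1$, this is the equation of Theorem \ref{main} with
$\lambda=g\sigma(E)$. If $g\sigma(E)\le-1$, the sequence $(-1)^n\psi(n)$ solves
such an equation with $\lambda=-g\sigma(E)$. In both cases $\sigma(E)\neq0$, so
$\psi$ on $[n,n+1]$ is a fixed linear function of $\psi(n)$ and $\psi(n+1)$. By
Theorem \ref{stair}, every polynomially bounded solution is then in $L^2(\R)$.
The spectral measures of $H_{KP}$ are again carried by the energies with a
nonzero polynomially bounded solution \cite{BS}, which proves the first claim.

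For $E\le0$ we have $\sigma(E)\ge1$. The negative spectrum is not empty, since
the quadratic form of $H_{KP}$ is negative on $e^{-g|x|/2}$.
\end{proof}

\section{Conclusions}

We have seen that a primitive substitution can localize all states, uniformly
in the energy and on the hull. The spectral type is therefore not a consequence
of self-similarity. It is not even determined by the substitution. If we keep
$\xi_N$, but put $v(a)=0$ for $x_a<\alpha^2$ and $v(a)=\lambda$ otherwise, we
obtain the Fibonacci potential, whose spectrum is purely singular continuous on
the whole hull \cite{DKL}. Nor does localization require a continuous Fourier
spectrum: our sequences are quasiperiodic, so their Fourier spectrum is pure
point.

The arithmetic hypothesis in Theorem \ref{stair} cannot be weakened. Let $f$ be
any step function with $d$ jumps per period. The phases for which
$V_\theta(n\pm q)\ne V_\theta(n)$ for some $1\le n\le q$ have measure at most
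$2dq\|q\alpha\|$. If $\alpha$ has unbounded partial quotients, this tends to
zero along a sequence of denominators. Almost every phase then has such a
threefold repetition for infinitely many $q$, which excludes eigenvalues
\cite{DP}. Together with Lemma \ref{dense} and Theorem \ref{stair}, this shows
that an irrational rotation admits a step function with almost surely pure
point spectrum {\it if and only if} its partial quotients are bounded.

Several problems remain. Our alphabets are very large; their size can be
computed from (\ref{small}), and we have not tried to minimize it. It would be
interesting to know whether two letters, or two values of the potential, are
enough. We also do not know the spectral type of our examples at weak coupling,
or that of (\ref{KP}) at the remaining energies. Finally, the proof relies on
monotonicity in the phase, and it does not decide the case of the Rudin-Shapiro
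sequence.

\end{document}
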